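\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\D{{\mathbb D}}
\renewcommand\P{{\mathbb P}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\hhat{\hat h}
\newcommand\cG{\mathcal G}
\newcommand\cE{\mathcal E}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\End{\operatorname{End}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Lie{\operatorname{Lie}}

\begin{document}

\title{Small points and families of simple abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhang conjectured that a non-torsion section of a non-isotrivial one-parameter family of simple abelian varieties of dimension $g\geq 2$ has only finitely many specializations of small N\'eron--Tate height. We prove this whenever the family has a semiabelian fiber, other than a torus, in which the section avoids the maximal compact subgroup. More generally, over bases of every dimension $d<g$, we prove the relative Bogomolov conjecture for sections of simple families that satisfy an explicit general position condition along a boundary divisor of toric rank one. No extra endomorphisms are needed. The proof compares two facts about a large multiple of the section: (1) near the boundary, it is sparse over a set of parameters of logarithmically small measure; and (2) away from the boundary, it is dense at the same scale. An auxiliary polynomial shows that these facts cannot coexist with a generic sequence of small points. A variant of the method applies to families without degenerate fibers.
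\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:A\to S$ be an abelian scheme of relative dimension $g$ over a smooth irreducible quasi-projective variety of dimension $d\geq1$, and let $P$ be a section, all defined over $\Qbar\subset\C$. When $S$ is a curve, the torsion values of $P$ are controlled by a theorem of Masser and Zannier \cite{MZ1, MZ2}.

\begin{theorem}[Masser--Zannier] \label{MZ}
Suppose that $d=1$, that $g\geq 2$, and that the generic fiber of $A$ is geometrically simple. If $P$ is not torsion, then $P(t)$ is torsion for only finitely many $t$.
\end{theorem}

\begin{remark}
Gao and Habegger have proved the corresponding statement in all dimensions, the relative Manin--Mumford conjecture \cite{GH}. For simple families it says that the torsion parameters are not Zariski dense if $d<g$.
\end{remark}

Let $\hhat$ be the fiberwise N\'eron--Tate height of a symmetric, relatively ample line bundle $L$ on $A$, and let $h\geq0$ be a Weil height on $S$. A conjecture of Zhang \cite[\S4]{Zh} predicts that, for non-isotrivial $A$, Theorem \ref{MZ} remains true when ``$P(t)$ is torsion'' is weakened to ``$\hhat(P(t))<\eps$'' for a suitable $\eps>0$. The relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite[Conjecture 1.2]{DGH2} makes the same prediction for the theorem of \cite{GH}.

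Such a height gap was obtained by DeMarco, Wang and Ye for the square of the Legendre family \cite{DWY}. DeMarco and Mavraki extended it to products of elliptic surfaces \cite{DM}, and K\"uhne to products of elliptic families over any base \cite{Ku2}. In each case the factors supply several measures to which small points must equidistribute, and one shows that these measures differ. A family with $\End(A)=\Z$ supplies only one measure. The difference map of Ullmo and Zhang is not available either, since points in different fibers cannot be subtracted; see the introduction of \cite{Ku2}.

This article treats simple families. We call $A$ {\em simple} if its generic fiber is simple over $\Qbar(S)$.

\begin{theorem} \label{curves}
Let $S$ be a curve and let $A$ be simple. Suppose that, at some point $s$ of the completion of $S$, the family has semiabelian reduction $\cG_s$ which is not a torus, and that some multiple of $P$ specializes to a point of $\cG_s(\C)$ outside its maximal compact subgroup. Then there is an $\eps>0$ such that
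$$\{t\in S(\Qbar): \hhat(P(t))<\eps\}$$
is finite.
\end{theorem}

If $\cG_s$ has toric rank $r$, its quotient by the maximal compact subgroup is $\R^r$. So the hypothesis on $P$ is the non-vanishing of one vector of local heights, at one degenerate fiber, for one embedding of $\Qbar$ in $\C$.

Now let $d$ be arbitrary. Suppose that $S$ is open in a smooth variety $\bar S$ (not necessarily complete), that $A$ extends to a semiabelian scheme $\cG$ over $\bar S$, and that $P$ extends to a section of $\cG$. Let $D\subset \bar S\setminus S$ be a smooth irreducible divisor over which $\cG$ is an extension of an abelian scheme $A_D$ by a torus of rank $r$. We say that $P$ {\em escapes along $D$} if
\begin{enumerate}
\item[(E1)] for some $s\in D(\C)$, the point $P(s)$ lies outside the maximal compact subgroup of $\cG_s(\C)$; and
\item[(E2)] the section of $A_D\to D$ induced by $P$ is non-degenerate.
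\end{enumerate}
Non-degeneracy is the usual rank condition on the Betti map, recalled in \S\ref{statements}. Condition (E1) forces $r\geq1$, and (E2) is vacuous when $d=1$.

\begin{theorem} \label{main}
Let $A$ be simple, and suppose that $P$ escapes along a divisor of toric rank $r$ with $rd<g$. If both $r$ and $d$ exceed $1$, assume also that $\End(A)=\Z$. Then there are a constant $c>0$ and a dense Zariski open set $S^\circ\subset S$ such that
$$\hhat(P(t))\geq c\,(1+h(t)) \qquad\text{for all } t\in S^\circ(\Qbar).$$
\end{theorem}

For $r=1$, the toric rank of the Jacobian of an irreducible curve with one node, this covers the whole range $d<g$ of the relative Bogomolov conjecture. The hypotheses can be checked in practice. We do so for the higher genus analogs of the points with constant abscissa studied in \cite{DWY}, and for the Pell family of \cite{MZ1}.

\begin{theorem} \label{hyperelliptic}
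Let $1\leq d<g$. Let $f\in\Qbar[x]$ be squarefree of degree $2g+1-d$ or $2g+2-d$, and let $a\in\Qbar$ satisfy $f(a)\neq0$. Let $P_a(t)$ be the class of $(a,y)-(a,-y)$ in the Jacobian of
$$y^2=(x-t_1)\cdots(x-t_d)f(x).$$
Then, for some $\eps>0$, the parameters $t\in\Qbar^{\,d}$ with $\hhat(P_a(t))<\eps$ are not Zariski dense. The same holds for the difference of the two points at infinity on $y^2=x^6+x+t$.
\end{theorem}

When $g\geq3$, a single torsion parameter can play the role of the degenerate fiber. This gives a criterion that also applies over complete curves.

\begin{theorem} \label{torsion}
Let $S$ be a curve, let $g\geq3$, and suppose that the monodromy action on $H_1(A_t,\R)$ is irreducible. If a multiple of $P$ meets the zero section at some point without being tangent to it, then the conclusion of Theorem \ref{curves} holds.
\end{theorem}

\begin{remark}
We do not prove either conjecture in full. For example, nothing is proved here about a section over a complete curve that has no torsion value.
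\end{remark}

Auxiliary polynomials were used for the Bogomolov problem in a fixed group by David and Philippon \cite{DP} and by Amoroso and David \cite{AD}, and the stretched embedding $x\mapsto(x,mx)$ comes from that line of work. Those arguments extrapolate to translates by torsion points. Here we extrapolate from one region of the parameter space to another, using the equidistribution theorem of \cite{Ku1, YZ}. The reduction of our density statement to quantitative nondivergence \cite{KM} is modeled on Beresnevich's treatment of rational points near manifolds \cite{Be}, and the use of submodularity follows \cite{ABRS}. For $g=1$, the behavior of the limiting measure at degenerate parameters was studied in \cite{DWY, DM, CDMZ}.

\subsection{Geometric and arithmetic statements} \label{statements}
Locally on $S(\C)$, choose a symplectic basis of $H_1(A_t,\Q)$, and coordinates $z\in\C^g$ on $\Lie A_t$ in which this basis forms the columns of $(I,\tau(t))$, with $\tau(t)$ in the Siegel upper half space. Writing $z=b_1+\tau b_2$ with $b_1,b_2\in\R^g$ identifies each fiber with $\R^{2g}/\Gamma$, for a fixed lattice $\Gamma\subset\Q^{2g}$. We write $z(t)$ for a logarithm of $P(t)$ and $b(t)=(b_1(t),b_2(t))$ for its {\em Betti coordinates}. The section is {\em non-degenerate} if $db$ has rank $2d$ somewhere. The curvature $\omega$ of the canonical metric on $L$ is a constant multiple of $\sum_j db_{1,j}\wedge db_{2,j}$. It is semipositive, and its kernel is that of $db$. For non-degenerate $P$, let $\mu$ be the probability measure on $S(\C)$ proportional to $(P^*\omega)^d$.

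The inequality $rd<g$ is exactly what allows us to fix a real number $\kappa$ with
\begin{equation} \label{kappa}
\frac gd<\kappa<\frac{2g-r}{2d-1}.
\end{equation}
For a large integer $m$, set
\begin{equation} \label{parameters}
\ell=m^{2g}, \qquad n=\lfloor m^{\kappa-1}\ell\rfloor .
\end{equation}
The {\em cell} centered at the point over $t_0$ with Betti coordinates $\beta=(\beta_1,\beta_2)$ is the holomorphic map $\Psi$ from the unit polydisk $\D^d\times\D^g$ to $A(\C)$ given by
\begin{equation} \label{cell}
\Psi(t',w)=\Big(t,\ \beta_1+\tau(t)\beta_2+\frac wm\Big), \qquad t=t_0+\frac{t'}{\ell}.
\end{equation}
Its {\em core} is the image of the open polydisk of radius $1/4$. The coordinates $t$ that we allow are specified in \S\ref{cells}. It takes about $m^{2g}\ell^{2d}$ cells to cover the part of $A$ over a fixed ball.

\begin{theorem} \label{sparse}
Under the hypotheses of Theorem \ref{main}, the section $P$ is non-degenerate, and there are $C,\delta>0$ with the following property. For all large $m$ there is an open set $\Omega_m\subset S(\C)$, with $\mu(\Omega_m)\geq(\log m)^{-C}$, such that $nP(\Omega_m)$ is covered by the cores of at most $m^{2g-\delta}\ell^{2d}$ cells.
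\end{theorem}

\begin{theorem} \label{dense}
Under the hypotheses of Theorem \ref{main}, there is a $c>0$ with the following property. For all large $m$ there is an open set $U_m\subset S(\C)$, with $\mu(U_m)\geq c$, such that every point of $\pi^{-1}(U_m)$ is the center of a cell whose core meets $nP(S)$.
\end{theorem}

A sequence $t_i\in S(\Qbar)$ is {\em generic} if each proper subvariety contains only finitely many of its terms. It is {\em small} if $\hhat(P(t_i))\to0$.

\begin{theorem} \label{transfer}
If the conclusions of Theorems \ref{sparse} and \ref{dense} both hold, then there is no generic small sequence.
\end{theorem}

\subsection{Proof of Theorems \ref{curves} and \ref{main}}
Under the hypotheses of Theorem \ref{main}, the three statements above exclude generic small sequences. Since $S$ has only countably many subvarieties over $\Qbar$, it follows that $\hhat(P(t))\geq\eps$ on a dense Zariski open set, for some $\eps>0$. Combining this with the height inequality of Theorem \ref{known}(1) below gives Theorem \ref{main}. For Theorem \ref{curves}, replace $P$ by the given multiple and take $D=\{s\}$. We have $r<g$ because $\cG_s$ is not a torus. \qed

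\medskip
Theorem \ref{hyperelliptic} is deduced in \S\ref{examples}, and Theorem \ref{torsion} is proved in \S\ref{torsion section}.

\section{Heights and cells}

This section collects the background on heights, together with the arithmetic and analytic estimates for a polynomial on $A$. We fix a number field $K$ over which all of our data are defined, and ``conjugate'' means conjugate under $\Gal(\Qbar/K)$. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on $m$ or on the points under consideration.

\subsection{Equidistribution}
The first part of the following theorem is due to Dimitrov, Gao and Habegger \cite{DGH1}, and the second to K\"uhne \cite[Theorem 1]{Ku1}. Both are also proved by Yuan and Zhang \cite[\S6.2]{YZ}.

\begin{theorem} \label{known}
Let $P$ be non-degenerate.
\begin{enumerate}
\item On a dense Zariski open subset of $S$, we have $h(t)\leq C(1+\hhat(P(t)))$.
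\item If $t_i$ is a generic small sequence, then the uniform probability measures on the conjugates of $t_i$ converge weakly to $\mu$.
\end{enumerate}
\end{theorem}

In particular, $h(t_i)$ is bounded. Moreover, if $\Omega$ is open, then for all large $i$ a proportion at least $\mu(\Omega)/2$ of the conjugates of $t_i$ lie in $\Omega$.

\subsection{Projective coordinates}
We are free to shrink $S$ and to replace $L$ by a power. So we assume that $S$ is a closed subvariety of an affine space, that $h$ is the naive height, and that $L$ is rigidified and gives projectively normal embeddings of the fibers. We also assume that $\Lie A$ has a basis $\partial_1,\dots,\partial_g$, viewed as translation-invariant vector fields along the fibers. In the setting of Theorem \ref{main}, we choose this basis to extend to a basis of $\Lie\cG$ at the generic point of $D$.

Choose generators $\theta_0,\dots,\theta_M$ of the $K[S]$-module $H^0(A,L)$ such that $\theta:A\to\P^M$ is an embedding onto a locally closed subvariety. For $t\in S(\C)$, put $\lambda(t)=1+\log^+|t|$, where $|t|$ is the largest absolute value of an affine coordinate. Let $\|\cdot\|$ be the canonical metric on $L$. The first estimate below is due to Silverman and Tate \cite{Si}.

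\begin{lemma} \label{tate}
We have $|h(\theta(x))-\hhat(x)|\leq C(1+h(\pi x))$ on $A(\Qbar)$, and
$\big|\log\max_j\|\theta_j(x)\|\big|\leq C\lambda(\pi x)$ on $A(\C)$.
\end{lemma}

\begin{proof}
Identify $[2]^*L$ with $L^4$. Each $\theta_j\circ[2]$ is a quartic form in $\theta$ with coefficients in $K[S]$. These forms have no common zero on $A$, so they generate an ideal of the homogeneous coordinate ring containing a power of each $\theta_j$. Hence, at each place $v$,
$$\Big|\log\max_j|\theta_j(2x)|_v-4\log\max_j|\theta_j(x)|_v\Big|\leq C\log^+|\pi x|_v+c_v,$$
with $c_v=0$ for almost all $v$. The right side is unchanged when $x$ is replaced by $2x$. Tate's telescoping sum now gives both estimates.
\end{proof}

\subsection{A Liouville inequality}
In the rest of this section, $\ell$ may be any integer with $1\leq\ell\leq m^{2g}$. Define
$$\Phi:A\to(\P^M)^3, \qquad \Phi(x)=\big(\theta(x),\ \theta(mx),\ \theta(\ell P(\pi x))\big).$$
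An {\em auxiliary polynomial of degree $k$} is a polynomial $F$ that is homogeneous of degree $k$ in each of the three groups of variables and has integer coefficients of absolute value at most $e^k$.

Suppose that the restriction of $F\circ\Phi$ to the fiber through $x$ vanishes to order at least $j$ at $x$, and let $\alpha$ be a multi-index with $|\alpha|=j$. Given a place $v$, dehomogenize $F$ by a coordinate of largest $v$-adic absolute value at $x$ in each of the three groups. This gives a function $f$, regular near $x$, and we set
$$|\partial^\alpha F|_v(x)=|\partial^\alpha f(x)|_v.$$
Since the lower derivatives vanish, this does not depend on the choices. We omit $v$ for the absolute value of $\C$, and we write $|F|(x)$ when $j=0$.

\begin{lemma} \label{liouville}
Let $F,x,\alpha$ be as above, with $\max\{j,k\}\leq T\leq m^C$ and $|\partial^\alpha F|(x)\neq0$. Assume that $x$ is algebraic and that $t=\pi x$ satisfies
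$$h(t)\leq C, \qquad \hhat(mx)\leq1, \qquad \hhat(\ell P(t))\leq1.$$
If $|\partial^\alpha F|\leq e^{-E}$ at a proportion at least $\vartheta$ of the conjugates of $x$, where $E>0$, then $\vartheta E\leq CT\log m$.
\end{lemma}

\begin{proof}
The expression $\theta_a\partial_i\theta_b-\theta_b\partial_i\theta_a$ is a section of $L^2$, hence a quadratic form in $\theta$ over $K[S]$. So $\partial_i$ sends each affine coordinate of the first group to a polynomial of degree at most $2$ in these coordinates, with coefficients in $K[S]$. In the second group the same formulas hold with an extra factor $m$. The coordinates of the third group, and those of $S$, are killed by $\partial_i$. By induction on $j$,
\begin{equation} \label{upper}
\log|\partial^\alpha F|_v(x)\leq CT\,(\log^+|t|_v+c_v+\eps_v\log m),
\end{equation}
where $c_v\geq0$ vanishes for almost all places of $K$, and $\eps_v$ is $1$ at archimedean places and $0$ elsewhere. Here we used that each differentiation contributes an integer factor at most $Cm(k+j)\leq m^C$.

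Sum over the places of $K(x)$ with the usual normalized weights. By the product formula, the left sides of (\ref{upper}) add up to
$$-k\big(h(\theta(x))+h(\theta(mx))+h(\theta(\ell P(t)))\big),$$
which is at least $-Ck$ by Lemma \ref{tate}. The conjugates in the statement account for archimedean weight at least $\vartheta/[K:\Q]$. Use the bound $-E$ for them and (\ref{upper}) for all other terms.
\end{proof}

\subsection{Growth on a cell} \label{cells}
A {\em chart} is a convex open subset of $\C^d$ with a local biholomorphism to $S(\C)$, together with choices of $\tau$ and $z$, on which the following are bounded: $(\Im\tau)^{-1}$, the logarithm $z(t)$, the first derivatives of $\tau$ and $z$, and the coefficients of the $\partial_i$ in the coordinates of $\C^g$. Any small coordinate ball is a chart. We will use one such ball, and one chart near $D$. Cells are always taken in one of these fixed charts, and we require that $\lambda(t)\leq C\log m$ on them.

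\begin{lemma} \label{lift}
Let $\phi$ be a holomorphic map from a polydisk to $A(\C)$, given in a chart by $(t,\beta_1+\tau(t)\beta_2+w)$, where $\beta\in\R^{2g}$ is constant and $t,w$ are holomorphic with $|w|\leq R$. Then $\theta\circ\phi$ has a holomorphic lift $\Theta$ to $\C^{M+1}\setminus\{0\}$ with
$$\big|\log\max_j|\Theta_j|\big|\leq C(R^2+\lambda(t)).$$
The constant does not depend on $\beta$.
\end{lemma}

\begin{proof}
On the universal cover, $\omega$ is a constant multiple of $dd^c\big(\Im z^{\mathsf T}(\Im\tau)^{-1}\Im z\big)$. Translating $z$ by $\beta_1+\tau\beta_2$ changes this potential by a pluriharmonic function. So $\phi^*\omega$ has a potential that is a constant multiple of $\Im w^{\mathsf T}(\Im\tau)^{-1}\Im w=O(R^2)$. On a polydisk, such a potential equals $-\log\|\sigma\|$ for some holomorphic frame $\sigma$ of $\phi^*L$. Take $\Theta_j=\phi^*\theta_j/\sigma$ and apply Lemma \ref{tate}.
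\end{proof}

For a cell $\Psi$, the lemma applies to all three components of $\Phi\circ\Psi$ with $R=O(1)$. Indeed, the three displacements are $w/m$, $w$, and
$$\ell\,\big(z(t)-b_1(t_0)-\tau(t)b_2(t_0)\big).$$
The last is bounded because $b_2$ is bounded and $|t-t_0|\leq1/\ell$. Substituting the three lifts into $F$ gives a holomorphic function $F_\Psi$ on $\D^{d+g}$ that depends linearly on $F$. It satisfies
\begin{equation} \label{growth}
|F_\Psi|\leq e^{Ck\log m}.
\end{equation}
If $F\circ\Phi$ vanishes to order at least $j=|\alpha|$ along the fiber at $\Psi(p)$, then
\begin{equation} \label{compare}
|\partial^\alpha F|(\Psi(p))\leq e^{Ck\log m}\,(Cm)^j\max_{|\gamma|=j}|\partial_w^\gamma F_\Psi(p)|.
\end{equation}

\section{The section near the boundary}

Here we prove Theorem \ref{sparse}. The point is that, as $t$ turns around $D$, the Betti coordinates of $P$ move in a fixed rational subspace, up to an exponentially small error.

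\subsection{Coordinates}
The conditions (E1) and (E2) fail only on proper real-analytic subsets of $D(\C)$. So we can choose a point $s_0\in D(\C)$ at which (E1) holds, at which the Betti map in (E2) is an immersion, and near which $\bar S\setminus S$ coincides with $D$. Take coordinates $(q,s)$ near $s_0$ with $D=\{q=0\}$, and write $q=e^{2\pi i\zeta}$ and $\zeta=x+iy$.

We use the standard uniformization of a semiabelian degeneration \cite[Chapter III]{FC}. Choose a symplectic basis whose first $r$ members span the vanishing cycles. Then
$$\tau=\tau^*(q,s)+\zeta\begin{pmatrix}Q&0\\0&0\end{pmatrix},$$
where $Q$ is a positive definite rational $r\times r$ matrix and $\tau^*$ is holomorphic across $q=0$. The coordinates of $\C^g$ extend to coordinates on $\Lie\cG$. Over $(0,s)$, the periods of $\cG$ span the same $\Q$-vector space as $\Z^g$ and the last $g-r$ columns of $\tau^*(0,s)$, and the last $g-r$ coordinates uniformize $A_D$. Since $P$ is a section of $\cG$, it has a logarithm $z(q,s)$ that is holomorphic across $q=0$.

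It follows that the region where $|x|<2$, $y$ is large, and $s$ lies in a small ball around $s_0$ is a chart. The affine coordinates of $S$ are meromorphic along $D$, so $\lambda\leq Cy$ on this chart.

\subsection{The limiting Betti map}
Let $b^0(x,y,s)$ be the Betti coordinates obtained by replacing $\tau^*(q,s)$ and $z(q,s)$ with $\tau^*(0,s)$ and $z(0,s)$. As $(\Im\tau)^{-1}$ and $\Re\tau$ are bounded,
\begin{equation} \label{error}
b-b^0=O(e^{-y}), \qquad db-db^0=O(e^{-y}).
\end{equation}
Split vectors into blocks of sizes $r$ and $g-r$. Write $z(0,s)=(z',z'')$, $b_2^0=(\beta',\beta'')$, and $\Im\tau^*(0,s)=(Y_{ij})_{i,j=1,2}$, and put
$$u(s)=\Im z'-Y_{12}Y_{22}^{-1}\Im z''.$$
The maximal compact subgroup of the fiber over $(0,s)$ is the image of the real span of the periods, so (E1) says that $u(s_0)\neq0$. Solving $z=b_1+\tau b_2$ gives
\begin{align*}
\beta'&=(yQ+Y_{11}-Y_{12}Y_{22}^{-1}Y_{21})^{-1}u(s),\\
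\beta''&=Y_{22}^{-1}(\Im z''-Y_{21}\beta'),\\
b_1^0&=\Re z(0,s)-\Re\tau^*(0,s)\,b_2^0-x\,(Q\beta',0).
\end{align*}
Let $W_0\subset\R^{2g}$ be the rational subspace spanned by the first $r$ coordinate vectors. Viewing $Q\beta'$ as a vector of $W_0$, we have
\begin{equation} \label{collapse}
b^0(x,y,s)=\tilde b(1/y,s)-x\,Q\beta',
\end{equation}
where $\tilde b(\sigma,s)$ is real-analytic near $(0,s_0)$.

\begin{lemma} \label{mass}
Let $\Omega(Y)\subset S(\C)$ be the set where $0<x<1$, $Y<y<Y+1$, and $s$ lies in a fixed small ball around $s_0$. For large $Y$,
$$\int_{\Omega(Y)}(P^*\omega)^d\geq Y^{-C}.$$
\end{lemma}

\begin{proof}
At $\sigma=0$ we have $\beta'=0$ and $\partial\beta'/\partial\sigma=Q^{-1}u\neq0$. Also at $\sigma=0$, the last $g-r$ entries of $b_1^0$ and $b_2^0$ are the Betti coordinates of the induced section of $A_D$. By (E2), the map $\tilde b$ is therefore an immersion into $\R^{2g}/W_0$ near $(0,s_0)$. For small $\sigma>0$, the derivative $\partial b^0/\partial x=-Q\beta'$ is a nonzero vector of $W_0$. Hence $b^0$ is an immersion for large $y$.

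The map $b^0$ is itself the Betti map of holomorphic data in $(\zeta,s)$. So the density $J$ of $(b^0)^*\omega^d$ in the coordinates $(x,y,s)$ is positive for large $y$. By (\ref{collapse}), $J$ is real-analytic in $(x,\sigma,s)$ across $\sigma=0$. Thus $J=\sigma^aJ_1$ for some integer $a\geq0$, where $J_1$ is real-analytic and $J_1(x,0,s)$ is nonnegative and not identically zero. The integral of $J$ over $\Omega(Y)$ is then at least $cY^{-a}$. By (\ref{error}), replacing $b^0$ with $b$ changes it by $O(e^{-Y})$.
\end{proof}

\subsection{Proof of Theorem \ref{sparse}}
Lemma \ref{mass} shows that $P$ is non-degenerate and that $\Omega_m=\Omega(6g\log m)$ has measure at least $(\log m)^{-C}$. Near $\Omega_m$, both $\lambda$ and $|\tau|$ are $O(\log m)$.

Put $\rho=1/(m\log^2m)$. Since $\kappa<2g$, we have $n\leq m^{4g}$, so $ne^{-y}=o(\rho)$ on $\Omega_m$. By (\ref{error}) and (\ref{collapse}), the vector $nb(t)$ lies within distance $\rho$ of $n\tilde b(1/y,s)+W_0$.

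Cut $\Omega_m$ into $O(\ell^{2d})$ pieces of diameter less than $1/(4\ell)$ in the coordinates $(\zeta,s)$. The function $\tilde b(1/y,s)$ has bounded derivatives and depends on only $2d-1$ real variables. So, on each piece, the values of $n\tilde b$ are covered by $O((n/\ell\rho)^{2d-1})$ balls of radius $\rho$. The torus $W_0/(W_0\cap\Gamma)$ is covered by $O(\rho^{-r})$ such balls. Consequently, the values of $nb$ on each piece are covered modulo $\Gamma$ by at most
$$m^{\kappa(2d-1)+r}(\log m)^C$$
balls of radius $3\rho$.

A displacement of size $3\rho$ in the Betti coordinates changes $z$ by $O(\rho\log m)=o(1/m)$. So the points over a given piece with Betti coordinates in a given ball lie in the core of a single cell. Finally, $\kappa(2d-1)+r<2g$ by (\ref{kappa}). \qed

\section{Monodromy and density}

We next prove Theorem \ref{dense}. Let $\tilde S$ be the universal cover of $S(\C)$. Let $V=\R^{2g}=H_1(A_t,\R)$, with its action of $\pi_1=\pi_1(S(\C))$, and let $V_\Q=H_1(A_t,\Q)$. For $t\in\tilde S$, let $\Pi_t\subset V$ be the image of $db_t$. We have
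$$b(\gamma t)=\gamma\, b(t)+c_P(\gamma), \qquad \gamma\in\pi_1,$$
for a cocycle $c_P$ with values in $\Gamma$. In particular, $\Pi_{\gamma t}=\gamma\Pi_t$.

We will use Manin's theorem of the kernel in the following form \cite{Co, Ch}: if $A$ has no constant part and $S$ is a curve, then $P\mapsto c_P$ induces an injection
\begin{equation} \label{manin}
A(S)\otimes\Q\hookrightarrow H^1(\pi_1,V_\Q).
\end{equation}

\subsection{A family of lattices} \label{lattices}
Let $\pi_1$ act linearly on $\R^e$. Let $H^1_t\subset H^2_t\subset\R^e$ be equivariant families of subspaces, each spanned by finitely many real-analytic vector functions on $\tilde S$. Suppose that, near a point $t_*\in\tilde S$, there is a real-analytic splitting
$$\R^e=E_t^1\oplus E_t^2\oplus E_t^3, \qquad H^1_t=E^1_t, \qquad H^2_t=E^1_t\oplus E^2_t.$$
Fix real numbers $a_1\leq a_2\leq a_3$, and let $G_{t,m}$ act on $E^i_t$ as multiplication by $m^{a_i}$. For a subspace $W\subset\R^e$, the quantity
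$$a(W)=a_3\dim W-(a_3-a_2)\dim(W\cap H^2_t)-(a_2-a_1)\dim(W\cap H^1_t)$$
is constant for $t$ outside a proper real-analytic subset of $\tilde S$, and we always mean this generic value. Put $\bar a=a(\R^e)/e$, so that $m^{-\bar a}G_{t,m}$ has determinant $1$.

\begin{lemma} \label{covering}
Suppose that $a(W)\geq\bar a\dim W$ for every $\pi_1$-invariant subspace $W$, and let $\Lambda\subset\R^e$ be a lattice. Let $B$ be a sufficiently small ball around $t_*$. Then for each $m$ there is an open set $U_m\subset B$, of at least half the Lebesgue measure of $B$, such that $G_{t,m}\Lambda$ has covering radius at most $Cm^{\bar a}$ for all $t\in U_m$.
\end{lemma}

\begin{proof}
The function $a$ takes finitely many values, is $\pi_1$-invariant, and satisfies
$$a(W+W')+a(W\cap W')\leq a(W)+a(W').$$
So the nonzero subspaces that minimize $a(W)/\dim W$ are closed under sums, and the largest of them is invariant. It follows that $a(W)\geq\bar a\dim W$ for {\em every} subspace $W$.

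The splitting decomposes $\bigwedge^j\R^e$ into summands indexed by $(j_1,j_2,j_3)$, on which $G_{t,m}$ acts by $m^{\sum a_ij_i}$. Let $p_t$ be the projection to the sum of those with $\sum a_ij_i\geq j\bar a$. Let $w\neq0$ be a decomposable $j$-vector, spanning $W$. For generic $t$, a basis of $W$ adapted to $H^1_t\subset H^2_t$ shows that $w$ has a nonzero component with $\sum a_ij_i=a(W)$. Hence $p_tw\neq0$ for some $t\in B$. By compactness of the Grassmannian,
\begin{equation} \label{sup}
\sup_{t\in B}\big|m^{-j\bar a}G_{t,m}w\big|\geq c\,\sup_{t\in B}|p_tw|\geq c\,|w|
\end{equation}
for all $m$ and all decomposable $w$.

The functions $t\mapsto|G_{t,m}w|^2$ lie in one finite-dimensional space of real-analytic functions. By \cite[Proposition 2.1]{Kl}, they are $(C,\alpha)$-good on a fixed neighborhood of $t_*$, with uniform constants. This means that, on each ball in the neighborhood, the proportion of points where the function is less than $\eps$ times its supremum is at most $C\eps^\alpha$. Take $B$ so small that $3^eB$ lies in this neighborhood.

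These are the two hypotheses of the nondivergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}: the covolumes of the primitive subgroups of $m^{-\bar a}G_{t,m}\Lambda$ are uniformly good on $3^eB$, and by (\ref{sup}) their suprema on $B$ are bounded below. The conclusion is that the proportion of $t\in B$ for which this lattice has a nonzero vector of length at most $\eps$ tends to $0$ with $\eps$, uniformly in $m$. Fix $\eps$ so that the proportion is at most $1/2$, and let $U_m$ be the complementary set. For $t\in U_m$ the lattice has fixed covolume and first minimum greater than $\eps$. Its covering radius is then bounded, by Minkowski's second theorem.
\end{proof}

\subsection{Invariant subspaces}

\begin{lemma} \label{invariant}
Under the hypotheses of Theorem \ref{main}, every proper $\pi_1$-invariant subspace $W$ of $V$ satisfies $W\cap\Pi_t=0$ for generic $t$.
\end{lemma}

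\begin{proof}
Let $\cE=\End_{\pi_1}(V_\Q)$. We first recall why a degenerate fiber forces $\cE=\End(A)\otimes\Q$. By \cite[\S\S4.2, 4.4]{De1}, the representation $V_\Q$ is semisimple, and $\cE$ carries a Hodge structure whose rational classes of type $(0,0)$ form $\End(A)\otimes\Q$ and include the center of $\cE$. Since $A$ is simple, this center is a field. So the irreducible constituents $V_i$ of $V\otimes\C$ are Galois conjugate. The monodromy around $D$ is unipotent and nontrivial, hence nontrivial on every $V_i$. Therefore no $V_i$ is unitary.

By \cite[Proposition 1.13]{De2}, we have $V\otimes\C=\bigoplus V_i\otimes M_i$, where each $V_i$ is a polarized complex variation of Hodge structure and each $M_i$ is constant. Not being unitary, $V_i$ has at least two Hodge types. As $V$ has only two, $M_i$ has only one. Thus $\cE\otimes\C=\prod\End(M_i)$ is of type $(0,0)$, and $\cE=\End(A)\otimes\Q$ is a division algebra.

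This algebra acts on the $r$-dimensional rational space of vanishing cycles, so $\cE=\Q$ if $r=1$. Whenever $\cE=\Q$, the representation $V$ is irreducible and $W=0$.

In the remaining case we have $d=1$. By semisimplicity, $W$ is the kernel of a nonzero $\psi\in\cE\otimes\R$, so it is a complex subspace of each $\Lie A_t$. So is $\Pi_t$, because $db_1+\tau\,db_2=dz-d\tau\,b_2$ is $\C$-linear. Since $\Pi_t$ is generically a complex line, either the lemma holds or $\Pi_t\subset W$ for all $t$. In the second case $\psi\circ b$ is constant, so $\psi\circ c_P$ is a coboundary. But $P$ is not torsion and $\cE$ is a division algebra, so by (\ref{manin}) the map $\cE\to H^1(\pi_1,V_\Q)$, $\psi\mapsto\psi\circ c_P$, is injective. It remains injective after tensoring with $\R$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{dense}} \label{density proof}
Choose $t_*$ where $db$ is injective. In \S\ref{lattices}, take
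$$\Lambda=\Gamma,\quad E^1_t=0,\quad E^2_t=\Pi_t,\quad E^3_t=\Pi_t^\perp,\quad a_1=a_2=1-\kappa,\quad a_3=1,$$
where $\perp$ refers to the Euclidean inner product. Then $\bar a=1-d\kappa/g<0$ by (\ref{kappa}). By Lemma \ref{invariant}, proper invariant subspaces have $a(W)=\dim W$, so Lemma \ref{covering} applies. The density of $\mu$ is bounded below on $B$, so $\mu(U_m)\geq c$.

Let $t\in U_m$ and $\beta\in V$. The covering radius of $G_{t,m}\Gamma$ is $o(1)$, so
$$\beta\equiv nb(t)+v+v' \pmod\Gamma, \qquad v\in\Pi_t,\quad |v|=o(n/\ell),\quad |v'|=o(1/m),$$
uniformly in $t$ and $\beta$. Write $v=n\,db_t(\xi)$ with $|\xi|=o(1/\ell)$. By Taylor's formula,
$$nb(t+\xi)=nb(t)+v+O(n/\ell^2),$$
and $n/\ell^2\leq m^{\kappa-1-2g}=o(1/m)$. Thus $nP(t+\xi)$ lies in the core of the cell centered at $(t,\beta)$. \qed

\section{The auxiliary polynomial}

This section contains the proof of Theorem \ref{transfer}. Throughout, $P$ is non-degenerate and $t_i$ is a generic small sequence. We first fix a sufficiently large $m$, and then let $i\to\infty$. For fixed $m$ and large $i$, the height conditions of Lemma \ref{liouville} hold for every torsion point over $t_i$ and for any fixed multiple of $P(t_i)$. The first two subsections are valid for any $\ell\leq m^{2g}$. Put $\nu=g+d=\dim A$.

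\subsection{The box principle}
Let $\Delta$ be the degree of the closure of $\Phi(A)$ in the Segre embedding. Let $B\subset S(\C)$ be a small closed ball on which $P^*\omega$ is positive. On the compact set $\pi^{-1}(B)$, the pullback by $\theta$ of the Fubini--Study form is at least $c\,\omega$. Since $[m]^*\omega=m^2\omega$ and $\Phi$ is an embedding,
$$\Delta\geq c\int_{\pi^{-1}(B)}(m^2\omega)^g\wedge(\ell^2\pi^*P^*\omega)^d\geq c\,m^{2g}\ell^{2d}.$$
We can therefore fix $c_0>0$ such that
\begin{equation} \label{k}
k=\lfloor c_0\,m^{2g}\ell^{2d}\rfloor<\Delta.
\end{equation}

\begin{lemma} \label{box}
Let $E\geq k$. Suppose we are given $J$ complex linear forms in the coefficients of $F$, with coefficients of absolute value at most $e^E$, where $JE=o(k^{\nu+2})$ as $m\to\infty$. For large $m$, there is an auxiliary polynomial $F$ of degree $k$, with $F\circ\Phi\not\equiv0$, at which all of these forms have absolute value at most $e^{-E}$.
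\end{lemma}

\begin{proof}
A general linear projection maps the closure of $\Phi(A)$ onto a hypersurface of degree $\Delta$ in $\P^{\nu+1}$. No nonzero form of degree $k<\Delta$ vanishes on it. So there are $H=\binom{k+\nu+1}{\nu+1}$ monomials of degree $(k,k,k)$ that are linearly independent on $\Phi(A)$. They have at least $e^{kH}$ combinations with integer coefficients in $[0,e^k]$. On these combinations, each form takes values in a disk of radius $e^{3E}$, which can be cut into at most $e^{10E}$ sets of diameter at most $e^{-E}$. Since $10JE<kH$, two combinations fall into the same set for every form. Their difference is the required $F$.
\end{proof}

\subsection{A zero estimate}

\begin{lemma} \label{zero}
Fix $\eta>0$, and let $T=\lceil m^\eta k\rceil$. Let $F$ be an auxiliary polynomial of degree $k$, and let $U_m$ be open with $\mu(U_m)\geq c$. Suppose that every point of $\pi^{-1}(U_m)$ is the center of a cell whose core contains a zero of $F\circ\Phi$ of multiplicity at least $T$. If $m$ is large, then $F\circ\Phi\equiv0$.
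\end{lemma}

\begin{proof}
Let $\Psi$ be such a cell, centered at $x$, with the zero at $\Psi(p)$. The function $u\mapsto F_\Psi((1-u)p)$ is holomorphic for $|u|\leq3$ and vanishes to order at least $T$ at $u=0$. By the Schwarz lemma and (\ref{growth}), we have $|F_\Psi(0)|\leq3^{-T}e^{Ck\log m}$. Since $k\log m=o(T)$, it follows from (\ref{compare}) that
$$|F|(x)\leq e^{-T}\qquad\text{for all } x\in\pi^{-1}(U_m).$$

For large $i$, a proportion at least $c/2$ of the conjugates of $t_i$ lie in $U_m$. Let $x$ be any torsion point over $t_i$. The same proportion of its conjugates lie over $U_m$. If $F(\Phi(x))\neq0$, then Lemma \ref{liouville}, with $j=0$ and with $k$ in the role of $T$, gives $cT/2\leq Ck\log m$. This is false for large $m$. So $F\circ\Phi$ vanishes at all torsion points of $A_{t_i}$, and hence on the whole fiber. These fibers are Zariski dense in $A$.
\end{proof}

\subsection{Proof of Theorem \ref{transfer}} \label{transfer proof}
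Suppose that a generic small sequence exists. Let $\ell$ and $n$ be as in (\ref{parameters}), and let $\delta$ be as in Theorem \ref{sparse}. Fix $\eta>0$ with $2\eta(\nu+1)<\delta$, and put
$$T=\lceil m^\eta k\rceil, \qquad E=m^{2\eta}k.$$

{\em Step 1: a polynomial that is small near $nP(\Omega_m)$.}
For each cell $\Psi$ provided by Theorem \ref{sparse}, consider the Taylor coefficients of $F_\Psi$ at $0$ of total degree less than $E$. They are linear forms in $F$, with coefficients at most $e^{Ck\log m}\leq e^E$ by (\ref{growth}). Their number $J$ satisfies
$$JE\leq Cm^{2g-\delta}\ell^{2d}E^{\nu+1}\leq Cm^{2\eta(\nu+1)-\delta}k^{\nu+2}=o(k^{\nu+2}).$$
Let $F$ be given by Lemma \ref{box}. The remaining Taylor coefficients are at most $e^{Ck\log m}$. So, on the polydisk of radius $1/2$,
\begin{equation} \label{small}
|F_\Psi|\leq 2^\nu e^{-E}+e^{Ck\log m}\sum_{j\geq E}(j+1)^\nu2^{-j}\leq e^{-E/2}.
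\end{equation}

{\em Step 2: it vanishes to high order along $nP(S)$.}
Let $j$ be the order of vanishing of $F\circ\Phi$ along $nP(S)$. Since $nP$ is a section, this order is detected by derivatives along the fibers. So there is an $\alpha$ with $|\alpha|=j$ such that $|\partial^\alpha F|(nP(t))\neq0$ on a dense Zariski open set, and in particular at $t_i$ for large $i$.

Suppose that $j<T$. By (\ref{small}), Cauchy's inequalities and (\ref{compare}), for all $t\in\Omega_m$ we have
$$|\partial^\alpha F|(nP(t))\leq e^{Ck\log m}(CmT)^Te^{-E/2}\leq e^{-E/3}.$$
For large $i$, a proportion at least $\frac12(\log m)^{-C}$ of the conjugates of $t_i$ lie in $\Omega_m$. Lemma \ref{liouville}, applied to $x=nP(t_i)$, gives
$$(\log m)^{-C}\,m^{2\eta}k\leq C\,m^\eta k\log m.$$
This is false for large $m$. Hence $j\geq T$.

{\em Step 3: it vanishes identically.}
By Step 2, $F\circ\Phi$ has multiplicity at least $T$ at every point of $nP(S)$. By the conclusion of Theorem \ref{dense} and Lemma \ref{zero}, we get $F\circ\Phi\equiv0$. This contradicts the choice of $F$. \qed

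\section{Hyperelliptic families} \label{examples}

To prove Theorem \ref{hyperelliptic}, we check (E1) and (E2) at a nodal curve, using potential theory in the plane.

\subsection{A convexity lemma}
Let $H\in\C[x]$ be monic and squarefree of degree $2g$. On the curve $y^2=H(x)$, of genus $g-1$, there is a unique differential $\xi=R(x)\,dx/y$ with purely imaginary periods and with $R$ monic of degree $g-1$. It has simple poles at the two points $\infty_\pm$, with residues $\mp1$. Let $G=\Re\int\xi$, where the integral starts at a ramification point. The function $G$ is single-valued and is odd under the hyperelliptic involution. In particular, it vanishes at every ramification point, and $|G|$ is a function of $x$.

\begin{lemma} \label{convex}
The zeros of $|G|$ lie in the convex hull of the roots of $H$. The polynomial $R$ does not vanish at any vertex of this convex hull.
\end{lemma}

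\begin{proof}
The function $|G|$ is subharmonic on $\C$, is harmonic exactly off its zero set $Z$, and equals $\log|x|+O(1)$ near infinity. So
$$|G|(x)=\int\log|x-s|\,d\varrho(s)+\text{const}$$
for a probability measure $\varrho$ with support $Z$. The compact set $Z$ contains the roots of $H$.

Suppose that $Z$ is not contained in their convex hull. Then $Z$ has a supporting line, touching it at a point $x_0$, that contains no root of $H$. Let $e$ be the outward unit normal. For $\eps>0$ and $s\in Z$, the ratio $|x_0+\eps e-s|/|x_0-\eps e-s|$ is at least $1$. It is at least $1+c\eps$ for small $\eps$ and for $s$ near a root. Therefore
$$|G|(x_0+\eps e)-|G|(x_0-\eps e)\geq c\,\eps.$$
But near $x_0$, the function $|G|$ is the absolute value of a smooth function vanishing at $x_0$, so the left side is $O(\eps^2)$. This contradiction proves the first claim.

Now let $x_0$ be a vertex, and let $e$ be the outward unit normal of a line that meets the convex hull only at $x_0$. The same integral gives $|G|(x_0+\eps e)-|G|(x_0)\geq c\,\eps$. If $R(x_0)=0$, the left side would be $O(\eps^{3/2})$.
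\end{proof}

Consider the nodal curve $y^2=(x-x_0)^2H(x)$ with $H(x_0)\neq0$, and let $p_\pm$ be the points of its normalization above the node. A point of its generalized Jacobian is a line bundle of degree $0$ on the normalization, with an isomorphism between the fibers at $p_+$ and $p_-$. The logarithm of the norm of this isomorphism, for a flat hermitian metric, is a continuous homomorphism to $\R$. It therefore vanishes on the maximal compact subgroup. For the divisor $\infty_+-\infty_-$, the canonical section has flat norm $e^{-G}$, so the homomorphism takes the value $\pm2G(p_+)$. By Lemma \ref{convex},
\begin{equation} \label{criterion}
\text{(E1) holds if $x_0$ is outside the convex hull of the roots of $H$.}
\end{equation}

\subsection{Proof of Theorem \ref{hyperelliptic}}
Move $a$ to $\infty$ by a M\"obius transformation. This changes the parameters birationally and the curves by isomorphisms over $\Qbar$. So we may assume that $f$ is monic of degree $2g+2-d$ and that $P$ is the class of $\infty_+-\infty_-$.

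Moving $t_1$ around the other branch points produces transvections along cycles that span $H_1$ and have pairwise intersection numbers $\pm1$. An invariant subspace either contains all of these cycles or is orthogonal to all of them. So the monodromy is irreducible, and the Jacobian is simple.

Let $x_0$ be a vertex of the convex hull of the roots of $f$. Let $D$ be the part of $\{t_1=x_0\}$ on which no other branch points collide. The relative Jacobian is semiabelian along $D$, of toric rank $1$, and $P$ extends to it. The abelian part is the Jacobian of $y^2=H(x)$, where
$$H(x)=(x-t_2)\cdots(x-t_d)\,f(x)/(x-x_0).$$
Choose a closed disk that contains the other roots of $f$ in its interior and does not contain $x_0$. Choose distinct points $t_2,\dots,t_d$ on its boundary. At this point of $D$, condition (E1) holds by (\ref{criterion}), and $R(t_j)\neq0$ for $j\geq2$ by Lemma \ref{convex}.

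We check (E2) at the same point. By the reciprocity law for differentials of the third kind, the Betti coordinates of $\infty_+-\infty_-$ are the periods of $\xi/2\pi i$, up to signs and order. Suppose they are stationary along a real path with velocities $\dot t_2,\dots,\dot t_d\in\C$. The derivative
$$\dot\xi=\Big(\dot R+\frac R2\sum_{j\geq2}\frac{\dot t_j}{x-t_j}\Big)\frac{dx}y$$
is regular at $\infty_\pm$, has at most double poles without residue over the $t_j$, and has no periods. So it is the differential of an odd function with at most simple poles over the $t_j$ and no other poles. Such a function has the form $N(x)/y$, where $\deg N\leq g$ and $N$ vanishes at the $2g+1-d>g$ fixed roots of $H$. Hence $N=0$ and $\dot\xi=0$. This gives $R(t_j)\dot t_j=0$, so $\dot t_j=0$ for all $j$. Thus (E2) holds, and Theorem \ref{main} applies.

Finally, consider $y^2=x^6+x+t$. The polynomial $x^6+x$ has five distinct critical values, so $x^6+x+t$ has Galois group $S_6$ over $\Qbar(t)$. This group acts irreducibly on the $2$-torsion of the Jacobian, which is therefore simple. At a singular parameter, rescale $x$ so that the double root is $1$. The sextic becomes a constant multiple of $x^6-6x+5$, which for $x=1+X$ equals
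$$X^2(X^4+6X^3+15X^2+20X+15).$$
The quartic has positive coefficients, and $6\cdot15\cdot20>20^2+6^2\cdot15$. By the Routh--Hurwitz criterion, its roots have negative real part. So (\ref{criterion}) holds at $X=0$, and Theorem \ref{curves} applies. \qed

\section{The proof of Theorem \ref{torsion}} \label{torsion section}

In this final section we use many multiples of $P$ at once. Near a torsion parameter they all lie on one analytic surface, and this replaces the sparseness of Theorem \ref{sparse}.

Replace $P$ by the given multiple, and take a coordinate $t$ centered at the intersection point, which we retain when shrinking $S$. Then $z(0)=0$ and $z'(0)\neq0$, so $P$ is non-degenerate. Suppose that a generic small sequence exists. Since $g\geq3$, we may replace (\ref{kappa}) and (\ref{parameters}) by
$$\frac{2g+1}5<\kappa<\frac g2, \qquad R=m^\kappa, \qquad \ell=\lfloor R^2\rfloor, \qquad N=\lfloor R^3/m\rfloor.$$
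Define $k$ by (\ref{k}), so that $k$ is comparable to $m^{2g}R^4$. Fix $\eta>0$ with $4\kappa+(g+5)\eta<2g$, and put
$$T=\lceil m^\eta k\rceil, \qquad E=m^{2\eta}R^2k.$$

\subsection{Vanishing along the multiples}
We may assume that the first coordinate $z_1(t)$ has a simple zero at $0$, so that $v(t)=z(t)/z_1(t)$ is holomorphic. Let $\Omega=\{|t|<1/R\}$, which has $\mu(\Omega)\geq cR^{-2}$. For $t\in\Omega$ and $1\leq n\leq N$, we have $nz(t)=nz_1(t)v(t)$ with $|nz_1(t)|\leq CR^2/m$.

Cover the disk of radius $CR^2/m$ by $O(R^2)$ open disks of radius $R/(4m)$. For each center $w_0$, define $\Psi:\D\times\D\times\D^{g-1}\to A(\C)$ by
$$\Psi(t',w_1,w')=\Big(t,\ \Big(w_0+\frac{Rw_1}m\Big)v(t)+\frac{(0,w')}m\Big), \qquad t=\frac{4t'}R.$$
Each of the points $nP(t)$ above equals $\Psi(t',w_1,0)$ for one of these maps, with $|t'|,|w_1|<1/4$.

Let $\beta=O(R^2/m)$ be the Betti coordinates of $w_0v(0)$ over $t=0$. Since $v$ and $\tau$ vary by $O(1/R)$, the map $\Psi$ differs from $\beta_1+\tau(t)\beta_2$ by $O(R/m)$. Also $\ell z(t)=O(R)$. So Lemma \ref{lift} applies to all three components of $\Phi\circ\Psi$, with displacements $O(R)$. It defines a function $F_\Psi$ that satisfies (\ref{growth}) and (\ref{compare}) with $e^{CR^2k}$ in place of $e^{Ck\log m}$.

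Expand $F_\Psi=\sum_\gamma f_\gamma(t',w_1)\,w'^{\,\gamma}$. For each $\Psi$ and each $|\gamma|<T$, consider the Taylor coefficients of $f_\gamma$ of degree less than $E$. The number $J$ of these linear forms satisfies
$$JE\leq CR^2T^{g-1}E^3\leq CR^8m^{(g+5)\eta}k^{g+2}=o(k^{g+3}).$$
Let $F$ be given by Lemma \ref{box}. Since $R^2k=o(E)$, the estimate in (\ref{small}) gives $|f_\gamma|\leq e^{-E/2}$ on the bidisk of radius $1/2$, for all $|\gamma|<T$.

Fix $n\leq N$, and suppose that $F\circ\Phi$ vanishes to order $j<T$ along $nP(S)$. Choose $\alpha$ as in Step 2 of \S\ref{transfer proof}. Derivatives of $F_\Psi$ of order $j$ at $w'=0$ involve only the $f_\gamma$ with $|\gamma|<T$. So, for $t\in\Omega$,
$$|\partial^\alpha F|(nP(t))\leq e^{CR^2k}(CmT)^Te^{-E/2}\leq e^{-E/3}.$$
Lemma \ref{liouville} at $nP(t_i)$ gives $R^{-2}E\leq CT\log m$, that is, $m^\eta\leq C\log m$. This is false for large $m$. Hence $F\circ\Phi$ vanishes to order at least $T$ along $nP(S)$ for all $1\leq n\leq N$.

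\subsection{Density of the multiples}
Let $\pi_1$ act on $\R\times V$ by $\gamma(x,\beta)=(x,\gamma\beta+x\,c_P(\gamma))$, so that the vector $(1,b(t))$ is equivariant. In \S\ref{lattices}, take $\Lambda=\Z\times\Gamma$ and
$$E^1_t=\R\,(1,b(t)), \qquad E^2_t=0\times\Pi_t, \qquad E^3_t=0\times\Pi_t^\perp,$$
with $(a_1,a_2,a_3)=(1-3\kappa,\ 1-\kappa,\ 1)$. Then
$$(2g+1)\,\bar a=2g+1-5\kappa<0.$$
Since $V$ is irreducible, a nonzero proper invariant subspace is either $0\times V$ or a complementary line. An invariant complementary line would make $c_P$ a coboundary, contrary to (\ref{manin}). As $a(0\times V)=2g-2\kappa>0$, Lemma \ref{covering} applies, and it gives open sets $U_m$ with $\mu(U_m)\geq c$.

Let $t\in U_m$ and $\beta\in V$. Choose a lattice point $(n,\beta_0)\in\Lambda$ whose image under $G_{t,m}$ is within $o(1)$ of the image of $\frac34N\,(1,b(t))-(0,\beta)$. Comparing the three components, we find $N/2\leq n\leq N$ and
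$$\beta+\beta_0=nb(t)+v_1+v_2, \qquad v_1\in\Pi_t,\quad |v_1|=o(N/\ell),\quad |v_2|=o(1/m).$$
Since $N/\ell^2=o(1/m)$, the Taylor expansion of \S\ref{density proof} shows that $nP(S)$ meets the core of the cell centered at $(t,\beta)$.

Lemma \ref{zero} now gives $F\circ\Phi\equiv0$, which contradicts the choice of $F$. So there is no generic small sequence, and Theorem \ref{torsion} follows. \qed

\end{document}
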